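# Stochastic acceleration among pinned time-dependent scatterers in every dimension $d\ge 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Newton's equation in a Poisson field of scatterers whose centres are fixed and whose potentials vary in time, for instance periodically. Recollisions are kept, the coupling is fixed, and correlations need not decay in time. For every $d\ge2$, outside a set of initial data of finite Liouville measure, we prove that the kinetic energy grows as $t^{2/5}$ and the displacement as $t$. We identify the joint scaling limit and prove that all moments converge.

## 1. Introduction

This paper concerns the long time behaviour of the solutions of
$$\ddot q(t)=-\nabla W(q(t),t),\qquad W(q,t)=\sum_iU_i(q-r_i,t).\tag{1.1}$$
The centres $r_i\in\mathbb R^d$ do not move. The potentials $U_i$ are independent, smooth and compactly supported in space. The main example is the inelastic Lorentz gas of Aguer, De Bièvre, Lafitte and Parris [ADLP],
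$$U_i(x,t)=\lambda_iV(M_i^{-1}x,\omega t+\phi_i),\tag{1.2}$$
with bounded couplings $\lambda_i$, uniform rotations $M_i$ and uniform phases $\phi_i$ in a torus. This potential is quasi-periodic in time, so waiting does not restore the randomness of a scatterer that has already been met.

From simulations and a random walk approximation, [ADLP] predicted that for $d\geq2$
$$\mathbb E|\dot q(t)|^2\sim t^{2/5},\qquad \mathbb E|q(t)|^2\sim t^2.\tag{1.3}$$
Soret and De Bièvre [SD] replaced (1.1) by a Markov chain with independent collisions. For that chain and $d>5$, they proved that the speed stays between $ct^{1/5-\nu}$ and $Ct^{1/5+\nu}$, with a probability that tends to one with the initial speed.

We prove (1.3) for equation (1.1) itself, with Poisson centres, in every dimension $d\ge2$ (Theorem 2.1). The Markov approximation and the condition $d>5$ are both removed, and the bounds on the exponent become a functional limit theorem for speed and position. We assume an isotropic law for the scatterers, as in [ADLP], and an initial velocity with a density. We do not treat lattice or hard-core arrangements of the centres.

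The closest result for a Newtonian dynamics is that of Dolgopyat and Koralov [DK]. They treat a static non-gradient force for $d\ge4$, where the speed is transient, and leave the recurrent dimensions open for lack of control on the slow motion. For (1.1) the limiting speed is recurrent when $d\le5$. The weak coupling theorems [KP, DGL, KR1], also for static fields, correspond to times of order $|\dot q(0)|^3$, and [KR2] goes slightly further. Here the energy needs a time $|\dot q(0)|^5$ to change.

Several ideas come from earlier work. The effective drift and variance of the energy were computed in [ADLP], and Bessel limits appear in [DK, SD]. Deducing self-averaging from the decorrelation of two particles is the idea of [BKR]. Our proof that two particles separate uses the forward and backward martingales of Lyons and Zheng [LZ]. It is close in spirit to Furstenberg's theorem and its quantitative version [BBP].

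Section 2 contains the model and the main result. In Section 3 we derive that result from a technical statement, Theorem 3.1. Sections 4 and 5 study one and two fast trajectories, and Section 6 studies the returns of the particle to its own track. Section 7 proves Theorem 3.1. The Appendix proves a non-degeneracy lemma.

## 2. The model

**Hypothesis 1.** *The medium $\Pi=\{(r_i,U_i)\}$ is a Poisson process of intensity $dx\,\pi(dU)$. Here $\pi$ is a finite measure on smooth functions $U(x,t)$ that vanish for $|x|\ge\frac12$ and are bounded in every $C^k$ norm, uniformly in $U$. It is invariant under time translations and under rotations of $x$, and $\pi(\partial_tU\not\equiv0)>0$.*

This covers (1.2) when $(\omega\cdot\nabla_\phi)V\not\equiv0$ and the couplings are not almost surely zero. The force is almost surely $O(\log(2+|q|))$, so solutions are global. We write $v=\dot q$ and $H=\frac12|v|^2+W(q,t)$.

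Given an axis, write $x=(z,y)\in\mathbb R\times\mathbb R^{d-1}$ and $X=(y,t)$. Set
$$u(X)=\int U(z,X)\,dz,\qquad \|f\|^2=\int\pi(dU)\int|f(y,0)|^2dy,$$
$$a=\tfrac12\|\partial_tu\|^2,\qquad b=\tfrac12\|\partial_{y_1}u\|^2 .$$
These constants are positive. More generally, for vectors $h_i$ in $X$-space,
$$\|(h_1\cdot\nabla_X)\cdots(h_k\cdot\nabla_X)u\|\ge c_k|h_1|\cdots|h_k|,\qquad c_k>0.\tag{2.1}$$
By compactness it is enough to show that the left side does not vanish for nonzero $h_i$. If it did, the derivative would vanish at all times, by stationarity. A derivative whose direction has a nonzero $y$-component is injective on functions supported in $|y|\le\frac12$. So some power of $\partial_t$ annihilates $u$, and $\partial_tu=0$ because $u$ is bounded. By rotation invariance all line integrals of $\partial_tU$ vanish. Hence $\partial_tU=0$, a contradiction.

Let $\Theta_t$ send $(\Pi,v(0))$, with $q(0)=0$, to the pair formed by the medium seen from $(q(t),t)$ and the velocity $v(t)$. This flow preserves the infinite measure
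$$\mu=\mathbb P\otimes dv.$$
To see this, average over $q(0)$, change variables by Liouville's theorem, and use the stationarity of $\Pi$.

The limit process is the solution of
$$dY=5ad\,dt+\sqrt{50aY}\,dB,\qquad dQ=\Big(\frac{2Y}{d(d-1)b}\Big)^{1/2}dB',\qquad Y_0=0,\quad Q_0=0,\tag{2.2}$$
where $B$ and $B'$ are independent Brownian motions in $\mathbb R$ and $\mathbb R^d$. Thus $2Y/(25a)$ is a squared Bessel process of dimension $2d/5$, and $Y_1/(25a)$ has the Gamma law of parameter $d/5$ [RY, Ch. XI].

**Theorem 2.1.** *Let $d\ge2$ and assume Hypothesis 1. There is an invariant set $\mathcal E$ with $\mu(\mathcal E^c)<\infty$ for which the following holds. Let $q(0)=0$, and let $v(0)$ be independent of the medium, with a bounded and compactly supported density. Put $p=\mathbb P(\mathcal E)$.*

*(i) If $p>0$ then, conditionally on $\mathcal E$, the process*
$$\big(T^{-1}|v(Tt)|^5,\ T^{-1}q(Tt)\big)_{0\le t\le1}$$
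*converges in law to $(Y,Q)$ as $T\to\infty$, for the uniform topology. On $\mathcal E^c$ it converges in probability to $(0,tw)$, for a random vector $w$. All moments of its supremum norm stay bounded.*

*(ii) For every $k>0$,*
$$\lim_{t\to\infty}\frac{\mathbb E|v(t)|^k}{t^{k/5}}=p\,(25a)^{k/5}\,\frac{\Gamma(\frac{d+k}5)}{\Gamma(\frac d5)},\qquad\lim_{t\to\infty}\frac{\mathbb E|q(t)|^k}{t^k}=p\,\mathbb E|Q_1|^k+\mathbb E(|w|^k1_{\mathcal E^c})<\infty.$$

*(iii) Almost surely $|v(t)|\le t^{1/5+o(1)}$. If $d>5$, then $|v(t)|=t^{1/5+o(1)}$ almost surely on $\mathcal E$.*

The probability $1-p$ is at most $\mu(\mathcal E^c)$ times the supremum of the initial density. For example, it is $O(r^{-d})$ if $v(0)$ is uniform in $r\le|v|\le2r$.

The exceptional set cannot be dropped. Take $U=U_0(|x|)+U_1(|x|)\cos(t+\phi)$, where $U_0$ has a strict local minimum at $0$ and $U_1$ vanishes near $0$. Isolated scatterers then trap a set of positive measure.

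## 3. Strategy of the proof

Throughout, $R$ is a large speed and $\varepsilon>0$ is small. We write $A\preceq B$, or $A=O_*(B)$, if $|A|\le R^{C\varepsilon}B$ for large $R$, with $C$ independent of $R$ and $\varepsilon$. We write $A\approx B$ if $A\preceq B\preceq A$. The number $\varepsilon$ is chosen after the finitely many constants $C$ involved.

An event is *negligible* if its probability is $O(R^{-N})$ for every $N$, uniformly in the parameters. Its complement holds *with overwhelming probability* (w.o.p.). We freely take unions of polynomially many negligible events.

The medium is w.o.p. *regular*, meaning that no unit ball within distance $R^{100}$ of the origin contains more than $\log R$ centres. Pathwise estimates are made on this event. The variable $\sup_q\#\{i:|r_i-q|\le1\}/\log(2+|q|)$ has all its moments. The quantities we average therefore have polynomially bounded moments, and negligible events change their conditional expectations by $O(R^{-N})$, w.o.p.

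Put $\delta=R^{-0.9}$ and $\tau=\delta\lfloor R^{3.8}\rfloor\sim R^{2.9}$. The multiples of $\delta$ are called *grid times*, and the intervals $I_j=[j\tau,(j+1)\tau)$ are called *periods*. Let $\mathcal F_j$ be generated by $(v,H)$ on $[0,j\tau]$.

A *test function* is a function $F=\phi(H)+\psi(v)$ such that, for $k\le3$,
$$\phi^{(k)}\preceq R^{-2k},\qquad\nabla^k\psi\preceq R^{-1-k}.$$
We require $\phi$ and $\psi$ to be supported where the respective speeds $r=\sqrt{2H}$ and $|v|$ are $\approx R$. With $\Delta_S$ the spherical Laplacian, define
$$\mathcal AF=a\,r^{1-d}\partial_r(r^{d-4}\partial_r\phi)+b|v|^{-3}\Delta_S\psi,\qquad D_F(J)=\int_J(\dot F-\mathcal AF)\,dt,\tag{3.1}$$
and put $D_j=D_F(I_j)$. Note that $\mathcal AF\preceq R^{-4}$.

**Theorem 3.1.** *(i) Let $\nu>0$. Among the points with $r=|v(0)|\ge R$, those at which one of the estimates*
$$|v(t)-v(s)|+|H(t)-H(s)|\le r^{\nu-1}(1+r|t-s|)^{1/2}\qquad(|s|,|t|\le r^{2.95}),\tag{3.2}$$
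$$r/2\le|v(t)|\le2r\qquad(|t|\le r^{5-\nu})\tag{3.3}$$
*fails have $\mu$-measure $O(R^{-N})$ for every $N$.*

*(ii) Let $v(0)$ be independent of the medium, with a bounded density supported in $|v|\le R^{1+\varepsilon/4}$. Let $F$ be a test function that vanishes below the speed $r_F\ge R^{1-\varepsilon}$. Then w.o.p.*
$$|\mathbb E(D_j\mid\mathcal F_{j-2})|\le R^{-2.3}\qquad(2\le j\le R^{5+\varepsilon}/\tau).\tag{3.4}$$

We record three consequences, in the setting of (ii).

First, by invariance of $\mu$, the estimates (3.2) and (3.3) hold w.o.p. around every grid time at which the speed exceeds $R^{1/2}$. Applied backwards, (3.3) shows that the speed stays below $3R^{1+\varepsilon/4}$ until time $R^{5+\varepsilon}$. We therefore cut functions off above the speed $4R^{1+\varepsilon/4}$ without further mention.

Second, let $m=\sup|\phi'|+\sup|\nabla\psi|$. For $J\subset I_j$ and any $\nu>0$, (3.2) gives
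$$|D_F(J)|\le R^\nu m(\tau/r_F)^{1/2}+O_*(R^{-1.1})\preceq R^{-1.05}.$$
By (3.4) and the martingale inequality of Lemma 4.1, w.o.p.
$$\sup_{t\le R^{5+\varepsilon}}|D_F([0,t])|\le R^{2\nu}m\,(R^{5+\varepsilon}/r_F)^{1/2}+R^{-0.04}.\tag{3.5}$$

Third, if $\eta_j\preceq1$ is $\mathcal F_{j-2}$-measurable, then
$$\sum_{j<n}\eta_jD_j=M_n+e_n,\qquad\big\|\sup_n|e_n|\big\|_2\le R^{-0.1},\tag{3.6}$$
where $M_n=\mathbb E\big(\sum_{j\ge2}\eta_j(D_j-\mathbb E(D_j|\mathcal F_{j-2}))\,\big|\,\mathcal F_n\big)$ is a martingale.

Theorem 3.1 says nothing about low speeds. We control them by applying it at every smaller scale. Fix a smooth $\chi\ge0$ supported in $[\frac12,2]$ with $\sum_{k\in\mathbb Z}\chi(2^{-k}s)=1$ for $s>0$, and put $\chi_r=\chi(|v|/r)$.

**Lemma 3.2.** *For all large $k$, the function*
$$G_R=\sup_{T\ge R^{5+\varepsilon}}\ \frac1T\,\sup_{t\le T}\Big(\int_0^t\chi_R\,ds+\Big|\int_0^t\chi_Rv\,ds\Big|\Big)$$
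*satisfies $\|G_R\|_{L^k(\mu)}\le CR^{-\varepsilon/10}$ for $R\geq1$.*

*Proof.* Let $g$ be the same expression with $T=R^{5+\varepsilon}$ in place of the first supremum. Suppose first that $|v(0)|\le R^{1+\varepsilon/4}$. Define $\phi$, vanishing at low speeds, by
$$\partial_r\phi=a^{-1}R^{-5}r^{4-d}\int_0^rs^{d-1}\chi(s/R)\,ds .$$
Then $\mathcal A\phi=R^{-5}(\chi_R+O_*(R^{-2}))$. Since $d\ge2$, we have $|\phi|\le CR^{3\varepsilon/4}$ and $m\le CR^{-2+\varepsilon/4}$. So (3.5) gives, w.o.p.,
$$\int_0^T\chi_R\,ds\le CR^{5+3\varepsilon/4+2\nu}.$$
The same bound holds for $|\int_0^t\chi_Rv\,ds|$. For this we use $\psi=R^{-5}\chi_R|v|^3v$, which satisfies $\mathcal A\psi=-(d-1)bR^{-5}\chi_Rv$.

For larger initial speeds, (3.3) forces $g=0$. Altogether
$$\mu(g>R^{-\varepsilon/5})=O(R^{-N}),\qquad\mu(g\ne0)\le CR^{2d},\qquad g\le CR.$$
Hence $\|g\|_k\le CR^{-\varepsilon/10}$ for $k\ge20d/\varepsilon$. Finally $G_R\le2\sup_n\frac1n\sum_{i<n}g\circ\Theta_{iT}$, and the maximal ergodic inequality applies. ∎

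**Proof of Theorem 2.1.**

*Step 1: the set $\mathcal E$.* Let $r$ run over $1,2,4,\dots$, and complete the partition of unity by $\chi_0=1-\sum_{r\ge1}\chi_r$. Let $h_r$ and $w_r$ be the Birkhoff limits of $\chi_r$ and $\chi_rv$, including $r=0$. By Lemma 3.2, $h=\sum h_r\le1$ and $w=\sum w_r$ belong to $L^k(\mu)$ for large $k$.

For $c>0$ the set $S=\{h>c\}$ is invariant and of finite measure. Therefore $\int_Sh\,d\mu=\int_S\sum\chi_r\,d\mu=\mu(S)$, and $h$ takes only the values $0$ and $1$. Put $\mathcal E=\{h=0\}$. Then $\mu(\mathcal E^c)<\infty$, and $w=0$ on $\mathcal E$.

Let $T=R^5$. Let $r_*$ be the largest power of two below $R^{1-\varepsilon/2}$, and put $\chi_*=\sum_{r\ge r_*}\chi_r$. Since $r_*^{5+\varepsilon}\le T$, Lemma 3.2 and dominated convergence give
$$\frac1T\int_0^{Tt}(1-\chi_*)\,ds\to t1_{\mathcal E^c},\qquad\frac1T\int_0^{Tt}(1-\chi_*)v\,ds\to tw.\tag{3.7}$$
The convergence is uniform in $t\le1$, and holds almost surely and in every $L^k(\mathbb P)$.

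*Step 2: an approximate martingale problem.* Define $\tilde Y$ as a function of $H=r^2/2$, vanishing at low speeds, and define $\tilde Q$, by
$$\partial_r\tilde Y=5dR^{-5}r^{4-d}\int_0^rs^{d-1}\chi_*(s)\,ds,\qquad\tilde Q(t)=R^{-5}\int_0^t\chi_*v\,ds.$$
Then $\mathcal A\tilde Y=5adR^{-5}\chi_*(r)$ and $0\le5r^4-R^5\partial_r\tilde Y\le5r^2r_*^2$. Consequently each of
$$R^{-5}|v|^5,\qquad R^{-5}\chi_*^2|v|^5,\qquad\tfrac1{25}R^5r^{-3}(\partial_r\tilde Y)^2$$
equals $\tilde Y+O(R^{-\varepsilon}(1+\tilde Y))$. Also $\tilde Q\preceq1$ w.o.p., by (3.5) with $\psi=R^{-5}\chi_*|v|^3v$.

Let $k$ be a polynomial on $\mathbb R^d$ and $F$ a test function. The increment of $k(\tilde Q)F$ over $I_j$ is
$$\int_{I_j}\big(k\,\mathcal AF+R^{-5}\chi_*F\,v\cdot\nabla k\big)dt+k(\tilde Q((j-2)\tau))\,D_j+O_*(R^{-2.15}).\tag{3.8}$$
Indeed $\tilde Q$ varies by $O_*(R^{-1.1})$ over three periods, while $D_F\preceq R^{-1.05}$ on subintervals of $I_j$, so we can integrate by parts.

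For a polynomial $g$, apply (3.8) to the terms of $g(\tilde Y)k+\psi_1\cdot\nabla k+\psi_2:\nabla^2k$, where
$$\psi_1=\frac{g\,\chi_*|v|^3v}{(d-1)bR^5},\qquad\psi_2=\frac{g\,\chi_*^2|v|^6\,(v\otimes v-|v|^2I/d)}{2d(d-1)b^2R^{10}} .$$
In these correctors $g$ is evaluated with $|v|^2/2$ in place of $H$, which changes it by $O_*(R^{-2})$. Both correctors are $O_*(R^{-1})$. The first cancels the term $R^{-5}\chi_*g\,v\cdot\nabla k$. The second cancels the traceless part of $R^{-5}\chi_*\psi_1\otimes v$.

Write $\Xi_t=(\tilde Y,\tilde Q)(Tt)$. Summing over $O(R^{2.1})$ periods and using (3.6), we obtain for every polynomial $f(y,x)$ of bounded degree
$$f(\Xi_t)=f(\Xi_0)+\int_0^t\Big(5ad\,\chi_*\partial_yf+25ay\,\partial_y^2f+\frac{y\,\Delta_xf}{d(d-1)b}+E_s\Big)ds+M_t+e_t.\tag{3.9}$$
Here $M$ is a martingale, $\|\sup|e|\|_2\to0$, and $|E_s|\le CR^{-\varepsilon}(1+y)|\nabla^2f|$.

*Step 3: passage to the limit.* For $f=(1+y^2+|x|^2)^n$ the integrand in (3.9) is bounded by $Cf$. Gronwall's lemma and then Doob's inequality bound any given moment of $\sup_{t\le1}|\Xi_t|$, if $\varepsilon$ is small in terms of its order.

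Polynomials of degree two give, for $u\le\eta$,
$$\mathbb E(|\Xi_{t+u}-\Xi_t|^2\mid\text{past})\le\mathbb E(\gamma\mid\text{past}),\qquad\mathbb E\gamma\le C\eta+o(1).$$
This implies tightness [EK, Theorem 3.8.6]. Limit points are continuous, since $\Xi$ moves by $O_*(R^{-1.05})$ in a period.

By (3.7), $\int_0^1|\chi_*-1_{\mathcal E}|\,ds\to0$. Moreover $\mathbb P(\mathcal E|\mathcal F_1)\to1_{\mathcal E}$, because $\tau\to\infty$. So we may condition (3.9) on $\mathcal E$ or on $\mathcal E^c$ in the limit. On $\mathcal E$ every limit point solves (2.2), which has a unique solution in law. On $\mathcal E^c$ it solves (2.2) without drift, and so vanishes. Together with (3.7) this proves (i), and (ii) follows.

*Step 4: almost sure bounds.* If $|v(n)|\ge n^{1/5+\nu}$ at a large integer time $n$, then (3.3) fails backwards from that time. The Borel–Cantelli lemma gives the upper bound.

Now let $d>5$, let $R$ run over the powers of two, and put $r_1=R^{1-3\varepsilon/4}$. By (3.7), almost surely on $\mathcal E$ and for large $R$, some period begins before $R^5$ with speed at least $r_*/4$. Start at the first such period. Stop when a period begins with speed below $r_1$, or at time $32R^5$.

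Take $\phi\ge0$ equal to $(r/r_1)^{5-d}$ for $r\ge r_1/2$, where it satisfies $\mathcal A\phi=0$. By (3.6) and optional stopping, the probability of stopping at low speed is at most $C(r_1/r_*)^{d-5}+CR^{-0.1}$. This is summable. So eventually $|v|\ge r_1/2$ on $[R^5,32R^5]$, and $\varepsilon$ is arbitrary. ∎

It remains to prove Theorem 3.1. The difficulty is that (3.4) conditions on the whole past, including slow episodes after which the particle might follow its own track. We will show that it keeps finding unexplored scatterers. Their positions spread its state over a small cube of phase space, and averaging over that cube has the same effect as averaging over the medium.

## 4. A single flight

**Lemma 4.1.** *Let $(\mathcal H_n)$ be a filtration and $k$ a fixed integer. Let $\xi_n$, $n\le R^C$, be $\mathcal H_{n+k}$-measurable, with polynomially bounded moments. Suppose $|\xi_n|\le\alpha$ w.o.p., where $\alpha\ge R^{-C}$. Then for every $\nu>0$, w.o.p., on every interval of indices,*
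$$\Big|\sum\big(\xi_n-\mathbb E(\xi_n|\mathcal H_n)\big)\Big|\le R^\nu\Big(\alpha^2+\sum\mathbb E(\xi_n^2|\mathcal H_n)\Big)^{1/2}.$$

*Proof.* Freedman's inequality [F] states that a martingale with increments bounded by $\alpha$ reaches $x$, with predictable variation at most $s$, with probability at most $\exp(-x^2/(2s+2\alpha x))$. Truncate the $\xi_n$ at $\alpha$, split the indices modulo $k$, and apply it for dyadic $s$. ∎

A *flight* is a piece of solution with initial speed $r\approx R$. Consider one with deterministic data at time $0$, and choose a $z$-axis within angle $1/10$ of $v(0)$. Let $\mathcal H_z$ be generated by the scatterers whose centres have coordinate at most $z$, and let $t_n$ be the hitting time of the level $n$.

For a test function $F$ and an interval $J\subset[0,R^{2.96}]$, put
$$\xi_n=D_F\big(J\cap[t_n+10/r,\ t_{n+1}+10/r]\big)\tag{4.1}$$
if $|v-v(0)|\le r/10$ up to $t_{n+1}$, and $\xi_n=0$ otherwise. This condition and the interval in (4.1) are $\mathcal H_{n+2}$-measurable. In a regular medium the particle has $z\ge n+8$ during that interval, and is within distance $15$ of $q(t_n)$. After a change on a negligible event, $\xi_n$ therefore depends only on $\mathcal H_{n+2}$ and on the scatterers within distance $20$ of $q(t_n)$.

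**Lemma 4.2.** *W.o.p., $\xi_n\preceq R^{-3}$ and $\mathbb E(\xi_n|\mathcal H_{n+2})\preceq R^{-7}$.*

*Proof.* We have
$$\dot F=\sum_i\big(\phi'(H)\,\partial_tU_i-\nabla\psi(v)\cdot\nabla U_i\big)(q-r_i,t)\preceq R^{-2},$$
which gives the first bound.

Condition on $\mathcal H_{n+2}$ and fix $t$ in the interval (4.1). We use the Mecke formula [LP, Theorem 4.1] for the remaining half-space:
$$\mathbb E\sum_if(r_i,U_i,\Pi)=\mathbb E\iint f\big(x,U,\Pi\cup\{(x,U)\}\big)\,dx\,\pi(dU).$$
An added scatterer that contributes at time $t$ has acted for a time $O(1/r)$. During that time both the old and the new path are within $O_*(R^{-2})$ of a straight line. It therefore changes the state at time $t$ by
$$\delta v=-\int_0^\infty\nabla U\,ds+O_*(R^{-3}),\qquad\delta H=\int_0^\infty\partial_tU\,ds+O_*(R^{-3}),$$
$$\delta q=-\int_0^\infty s\nabla U\,ds+O_*(R^{-4}),$$
where the integrands are evaluated at $(q-x-sv,\,t-s)$.

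Expand the summand of $\dot F$ to first order in these changes. The remainder is $O_*(R^{-6})$. The term of order zero integrates to zero in $(x,U)$, by compact support and stationarity. Let $K(x,t)$ be the covariance function of $W$. It is radial in $x$, hence even in $t$. The first order term integrates to
$$-\phi''\int_0^\infty\partial_t^2K(sv,s)\,ds+\phi'\int_0^\infty s\,\partial_t\Delta K(sv,s)\,ds+\nabla_v\cdot(A\nabla_v\psi),$$
where $A(v)=-\int_0^\infty\nabla^2K(sv,s)\,ds$.

Now expand $K$ in its time variable. By evenness, the relative errors are $O_*(R^{-2})$. Let $k(z)=\partial_t^2K(ze,0)$ for a unit vector $e$, so that $\int_0^\infty k=-a$. The first two terms become
$$\frac a{|v|}\phi''+\frac{\phi'}{|v|^3}\int_0^\infty\big(z^2k''+(d-1)zk'\big)dz=\frac a{|v|}\phi''+\frac{(d-3)a}{|v|^3}\phi'.$$
The matrix $A$ becomes $b/|v|$ times the projection on $v^\perp$. The total is $\mathcal AF+O_*(R^{-6})$, and we integrate over a time $O(1/r)$. ∎

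**Proof of (3.2).** As long as $|v-v(0)|\le r/10$, Lemmas 4.1 and 4.2 give
$$D_F(J)\preceq R^{-3}(1+R|J|)^{1/2}.$$
The integral of $\mathcal AF$ over $J$ obeys the same bound. Take $F=H/R^2$ and $F=v_i/R^2$, cut off away from the speed $r$. We get
$$|v(t)-v(s)|+|H(t)-H(s)|\preceq R^{-1}(1+R|t-s|)^{1/2}.$$
In particular, w.o.p. the condition on $v$ is never violated.

The time-reversed medium also satisfies Hypothesis 1, which covers negative times. Now take $r\in[R,2R]$ and $\varepsilon$ small in terms of $\nu$, and sum over dyadic scales. ∎

## 5. Two flights in the same medium

In this section flights last at most $10\tau$. By (3.2), their direction changes by $O_*(R^{-2}(1+l)^{1/2})$ over a length $l$, hence by $O_*(R^{-0.05})$ in all.

Two flights form a *typical pair* if the joint law of the medium and of their states at two given times is at most $R^C$ times the product of $\mathbb P$ and Lebesgue measure. This law may be restricted to an event. Whatever holds w.o.p. for deterministic states holds w.o.p. for a typical pair. By Liouville's theorem, the definition does not depend on the two given times.

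**Proposition 5.1.** *For a typical pair, w.o.p., the part of either flight that lies within distance $R^{0.02}$ of the path of the other has length at most $R^{1.35}$.*

We may assume that the two initial states are independent and uniform. If the angle between the two initial lines exceeds ten times the bound on the change of direction, the length in question is $O_*(R^{0.07})$.

Otherwise both flights are graphs $X^j(z)=(y_j(z),t_j(z))$ with slopes $y_j'\preceq R^{-0.05}$, over an axis taken from a polynomial net. They may be travelled in opposite senses. By a union bound we fix the axis and an interval $J$ with integer ends, and assume that both graphs cover the $10$-neighbourhood of $J$. The equations of motion read
$$y''=t'^2(-\nabla_yW+y'\partial_zW),\qquad t''=t'^3\partial_zW.\tag{5.1}$$

We use two ways of measuring the difference of the flights:
$$\text{(I)}\quad Z=y_1-y_2,\ \ \sigma=1;\qquad\qquad\text{(II)}\quad Z=X^1-X^2,\ \ \sigma^2=|Z|^2+R^{2.2}|Z'|^2.$$
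In the variables $(X,y',Rt')$, the system (5.1) is a perturbation of free motion of size $O_*(R^{-2})$ in $C^2$. On bounded intervals its flow is thus $O_*(R^{-2})$-close to the free flow in $C^1$. This gives three facts in both cases, using the mean value theorem in case (II).

(a) $Z''\preceq R^{-2}\sigma$, and $\sigma$ varies by a factor $1+o(1)$ on bounded intervals.

(b) *Freezing* changes $Z''(z)$ by $O_*(R^{-4}\sigma)$. By freezing we mean that, on the right side of (5.1), we replace the graphs by their tangents at a point within bounded distance of $z$.

(c) Replacing these tangents by lines of constant $X$, while keeping the factors $t_j'^2$ and dropping the terms in $\partial_zW$, changes $Z''(z)$ by a further $O_*(R^{-2.05}\sigma)$.

Prescribe the states of both flights at their left ends. Let $c(z)\preceq1/\sigma$ be determined by the graphs up to $z-2$, and let it be nonzero on $l$ unit intervals. After freezing at $z-2$, the integral of $c\cdot Z''$ over $[n,n+1]$ has mean zero given $\mathcal H_{n-1/2}$, because $\mathbb E\nabla W=0$. Since $l\le R^4$, Lemma 4.1 and (b) give, w.o.p.,
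$$\int c\cdot Z''\,dz\preceq R^{-2}(1+l)^{1/2}.\tag{5.2}$$
We could equally prescribe the right ends. So, for a typical pair, (5.2) also holds when $c(z)$ is determined by the graphs beyond $z+2$.

The next lemma subtracts these two estimates. Put $\ell(Y)=1+|\{z\in J:|Z|\le Y\}|$ and
$$\Sigma=\int\pi(dU)\int g\otimes g\,dy,\qquad g=t_1'^2\nabla_yu(y_1-y,t_1)-t_2'^2\nabla_yu(y_2-y,t_2).$$
In case (II) we extend $\Sigma$ by zero in the time direction.

**Lemma 5.2.** *Let $R^{0.04}\le\Lambda\le R^{4/3}$ and $1\le Y\le\infty$. Let $\Gamma(Z,Z')$ be a vector function that vanishes for $|Z|>Y$ and satisfies*
$$\Gamma\preceq\sigma^{-1},\qquad\partial_Z\Gamma\preceq\sigma^{-2},\qquad\partial_{Z'}\Gamma\preceq\Lambda\sigma^{-2},\qquad\partial^2\Gamma\preceq\Lambda^2\sigma^{-3}.$$
*Then w.o.p.*
$$\int_J\operatorname{tr}(\Sigma\,\partial_{Z'}\Gamma)\,dz\preceq R^{-2}\ell(2Y)^{1/2}+\Lambda R^{-4.04}\ell(2Y).$$

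*Proof.* Let $\Gamma_\pm(z)$ be the value of $\Gamma$ at $z$ along the tangent to $Z$ at $z\pm2$. By the two versions of (5.2),
$$\int_J(\Gamma_+-\Gamma_-)\cdot Z''\,dz\preceq R^{-2}\ell(2Y)^{1/2}.$$
By (a) and Taylor's formula, the integrand equals
$$Z''(z)\cdot\partial_{Z'}\Gamma\int_{-2}^2Z''(z+s)\,ds+O_*(R^{-4}+\Lambda^2R^{-6}).$$
Prescribe the left ends, and freeze all factors at $z-4$, with an error of the same size. For $z\in[n,n+1]$ the frozen forces involve only scatterers beyond $n-5/2$. By (c) and the formula for the covariance of Poisson sums, the mean given $\mathcal H_{n-5/2}$ is
$$\operatorname{tr}(\Sigma\,\partial_{Z'}\Gamma)+O_*(\Lambda R^{-4.05}).$$
By Lemma 4.1 the fluctuations add up to $O_*(\Lambda R^{-4}\ell(2Y)^{1/2})$. All errors are supported where $|Z|\le2Y$, and the lemma follows. ∎

We first show that two flights separate, however close they are.

**Lemma 5.3.** *There is $l_*\approx R^{4/3}$ such that, w.o.p., every subinterval of $J$ of length $l_*$ contains a point where $|y_1-y_2|>3$.*

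*Proof.* Suppose first that $|y_1-y_2|\le6$ and $|t_1-t_2|\le c_0$ on an interval of length $l$, where $c_0$ is a small constant. Use case (II). For such $Z$,
$$\|\nabla_yu(\cdot+Z)-\nabla_yu\|\ge c|Z|.$$
For small $Z$ this follows from (2.1). For the other values it follows by continuity, since a nonzero function with compact support in $y$ has no period in $y$. Therefore
$$\operatorname{tr}\Sigma\ge c\,t_1'^4|Z|^2-O_*(R^{-4.2}\sigma^2).$$

Take
$$\Lambda=R^{4/3-C_1\varepsilon},\qquad S^2=|Z|^2+\Lambda^2|Z'|^2,\qquad\Gamma=\frac{\Lambda Z'}{S\sigma}.$$
Then
$$\partial_{Z'}\Gamma=\frac\Lambda{S\sigma}\Big(I-\frac{\Lambda^2Z'\otimes Z'}{S^2}\Big)+O(R^{1.1}\sigma^{-2}),$$
and the matrix in parentheses is at least $|Z|^2/S^2$. Since $\sigma\le S$,
$$\operatorname{tr}(\Sigma\,\partial_{Z'}\Gamma)\ge c\,\Lambda t_1'^4(|Z|/S)^4-O_*(\Lambda R^{-4.2}).\tag{5.3}$$

On an interval $[z_0,z_0+\Lambda]$, apply (5.2) with a constant vector of length $1/S(z_0)$, stopped if $S$ exceeds $10S(z_0)$. It shows that $\Lambda Z'$ varies by $O_*(R^{-2}\Lambda^{3/2})S(z_0)$. This is $o(S(z_0))$ if $C_1$ is large. Hence the stop does not occur, and $Z$ is affine up to $o(S(z_0))$. It follows that $|Z|\ge cS$ on a fixed proportion of the interval.

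For $l\ge\Lambda$, (5.3) and Lemma 5.2 now give $\Lambda R^{-4}l\preceq R^{-2}l^{1/2}$. Thus $l\preceq R^{4/3}$, and we choose $l_*$ larger than this bound.

It remains to remove the condition on the times. Suppose that, with non-negligible probability, $|y_1-y_2|\le3$ on a fixed interval of length $l_*$. Let flight 3 be an independent copy of flight 2 in the same medium. Divide the values of $(t,Rt')$ at the left end of the interval into polynomially many cells of side $R^{-2}$.

By the Cauchy–Schwarz inequality, with non-negligible probability flights 2 and 3 lie in the same cell and both stay within distance $3$ of flight 1. By (3.2), $t'$ varies by $O_*(R^{-3}l_*^{1/2})$ on the interval, so $t_2-t_3\preceq R^{-1}$ throughout. This contradicts the first part of the proof. ∎

**Proof of Proposition 5.1.** Use case (I). Over a length $R^{4/3-C\varepsilon}$, the function $Z$ stays within $1$ of its tangent. So, on one side of each point given by Lemma 5.3, we have $|Z|\ge2$ over such a length. There the two terms of $g$ have disjoint supports. Consequently
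$$\int_{J'}\operatorname{tr}\Sigma\,dz\succeq R^{-4}|J'|\qquad\text{for every interval }J'\subset J\text{ with }|J'|\ge3l_*.\tag{5.4}$$

For dyadic $\theta$ with $R^4\theta^2\ge3l_*$, cut $J$ into blocks of length $R^4\theta^2$, the last one possibly shorter. Mark a block if it contains a point where $|Z|\le R^4\theta^3$ and $|Z'|\le\theta$. Let $N_\theta$ be the number of marked blocks, and $N_*=1+\max_\theta N_\theta$. We claim that
$$\ell(Y)\preceq N_*R^4\theta^2\qquad\text{if }Y\preceq R^4\theta^3.\tag{5.5}$$

Given a point with $|Z|\le Y$, let $\theta'\ge\theta$ be the smallest scale at which it marks its block. The scales $\theta'\preceq\theta$ contribute as claimed. For the other scales, $|Z'|>\theta'/2$ at that point. Cut its block into $O_*(1)$ pieces on which $Z'$ varies by less than $\theta'/4$. Each piece containing such a point contributes at most $CY/\theta'\preceq R^4\theta^2$. There are $O(\log R)$ scales, so (5.5) holds.

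Now let $N_\theta\ge2$, which forces $\theta\preceq R^{-0.05}$. Throughout a marked block we have $|Z'|\le\vartheta$ and $|Z|\le Y/2$, for some $\vartheta\approx\theta$ and $Y\approx R^4\theta^3$. Apply Lemma 5.2 with $\Lambda=1/\vartheta$ and
$$\Gamma=\beta(Z/Y)\,\frac{Z'}{(|Z'|^2+\vartheta^2)^{1/2}},$$
where $\beta\ge0$ is supported in the unit ball and equals $1$ on the ball of radius $\frac12$. The matrix $\partial_{Z'}\Gamma$ is nonnegative, and is at least $c/\vartheta$ on marked blocks. By (5.4) and (5.5),
$$(N_\theta-1)\,\theta\preceq\theta N_*^{1/2}+R^{-0.04}\theta N_*.$$
Hence $N_*\preceq1$. Finally, (5.5) gives $\ell(2R^{0.02})\preceq R^{4/3+0.04/3}$, and this exponent is less than $1.35$. ∎

**Corollary 5.4.** *Fix $N$ and a test function $F$. W.o.p. the medium has the following properties, for all grid times $t$ and all intervals $J\subset[t,t+4\tau]$ with grid endpoints. The states considered are taken at time $t$ and have speed $\approx R$.*

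*(i) The average of $D_F(J)$ over any lattice cube of states of side $R^{-N}$ is at most $R^{-2.32}$ in absolute value.*

*(ii) Suppose $|J|\ge\tau/4$. For every curve of length at most $R^{6.1}$, the states whose flights stay within $R^{0.015}$ of that curve throughout $J$ have Lebesgue measure at most $R^{-N}$.*

*Proof.* By Fubini's theorem, w.o.p. the pairs of states that violate Proposition 5.1 have measure smaller than any fixed power of $1/R$.

(i) Let $\bar\xi_n$ be the average of (4.1) over the cube, for a common axis. If two flights reach the level $n$ at distance more than $40$, their variables $\xi_n$ are independent given $\mathcal H_{n+2}$. Lemma 4.2 and Proposition 5.1 give
$$\sum_n\mathbb E(\bar\xi_n^2|\mathcal H_{n+2})\preceq R^{-6+1.35},\qquad\sum_n|\mathbb E(\bar\xi_n|\mathcal H_{n+2})|\preceq R^{-3.1}.$$
By Lemma 4.1 the average is $O_*(R^{-2.325})$.

(ii) Suppose that the measure exceeds $R^{-N}$. Choose two states in this set and two times in $J$, all independently and uniformly. The neighbourhood of the curve is covered by $R^{6.1}$ balls of diameter $R^{0.02}$. So the two positions are within distance $R^{0.02}$ with probability at least $R^{-6.1}$. The flights have length $\approx R^{3.9}$, so Proposition 5.1 bounds the same probability by $O_*(R^{1.35+0.02-7.8})=O_*(R^{-6.43})$. This is a contradiction. ∎

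## 6. Estimates on the returns

From now on we take $q(0)$ uniform in the unit cube. This does not change the law of $(v,H)$. Given the medium, the state $\mathsf x(t)=(q(t),v(t))$ then has a bounded density at every time.

Put $\rho=R^{0.01}$. A *site* is a ball $B(c,\lambda)$ with $c\in\mathbb Z^d$ and $\lambda\in\{\rho,10\rho\}$. A *crossing* of the site is a flight of duration $3\delta$, between grid times, that enters $B(c,\lambda/2)$ and has both ends outside $B(c,3\lambda)$.

Divide space into cubes of side $R^{-A}$, where $A$ is a large constant. A scatterer is *movable* if its cube meets the site. Let $\mathcal G$ contain all information on the medium except the positions of the movable scatterers inside their cubes. Given $\mathcal G$, these positions are independent and uniform. Resampling them gives a medium $\Pi'$ with the same law as $\Pi$.

**Lemma 6.1.** *On a $\mathcal G$-measurable event of overwhelming probability, the following holds for crossings in any medium compatible with $\mathcal G$.*

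*(i) Fix the state at either end of a crossing. Given $\mathcal G$, the state at the other end has a density whose supremum and BV norm are at most $R^C$.*

*(ii) Take two crossings whose directions are opposite up to an angle $R^{-0.55}$, and fix the state at one end of each. Given $\mathcal G$, the states at the other two ends have a joint density bounded by $R^C$.*

The proof is in the Appendix. Part (ii) needs the time dependence of the potential, since in a static medium a path can be retraced exactly.

A period is *fast* if its initial speed lies in $[R^{1-10\varepsilon},R^{1+10\varepsilon}]$. Let $t$ be a grid time in a fast period. A *target* at time $t$ is a point $c\in\mathbb Z^d$ within $\rho/4$ of the segment
$$\{q(t)+sv(t):\delta\le s\le2\delta\}.$$
The particle crosses both sites centred at $c$ during $[t,t+3\delta]$. The *last visit* of the target is the largest $s\in[0,t]$ with $|q(s)-c|\le30\rho$. By (3.2), it satisfies $s<t-5\tau$. If there is no such $s$, the target is *fresh*. A period is *free* if it is fast and has a fresh target.

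**Proposition 6.2.** *W.o.p., for any two fast periods $I$ and $I'$ before time $R^{5+\varepsilon}$, at most $R^{1.6}$ grid times of $I'$ have a target whose last visit lies in $I$.*

*Proof.* For each such time $t$ choose a target $c$, with last visit $s\in I$. We distinguish three cases according to the angle between $v(s)$ and $v(t)$. Put $\theta=R^{-0.56}$.

*Angle between $\theta$ and $\pi-\theta$.* Cut both paths into $O_*(R^{1.02})$ arcs of a common length $\approx R^4\theta^2$, on which the direction varies by less than $\theta/10$. Each arc of $I'$ comes within $31\rho$ of $O(1)$ arcs of $I$. A transversal pair of arcs is that close over a length $O(\rho/\theta)$. This case accounts for $O_*(R^{1.59})$ times.

*Angle less than $\theta$.* Let $t$ be the first time of this type, and let $s'$ be the grid time in $[s+\delta,s+2\delta)$. By a union bound we regard $t,s',c$ as fixed. Use the site $B(c,\rho)$.

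At the cost of a factor $R^C$, we may take $\mathsf x(t+3\delta)$ uniform and independent of the medium. Given this state and $\Pi'$, the state $\mathsf x(t)$ has density at most $R^C$, by Lemma 6.1(i). On the event considered, the particle meets no movable scatterer during $[s',t]$. So $\mathsf x(s')$ is the image of $\mathsf x(t)$ under the backward flow of $\Pi'$. This flow preserves volume, however slowly the particle moves in between.

The flights of duration $2\tau$ that follow $s'$ and $t+3\delta$ avoid the movable scatterers. They therefore form a typical pair in $\Pi'$. Both advance monotonically along a common axis. Hence all but $O_*(1)$ of the times of this type give points of the second flight within $31\rho$ of the first. By Proposition 5.1 there are $O(R^{1.35})$ such times.

*Angle more than $\pi-\theta$.* Define $t,s',c$ in the same way. The remaining times of this type now give encounters between the flight that follows $t+3\delta$ and the flight that *precedes* $s'$. If the latter avoids $B(c,2\rho)$, the previous argument applies.

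Otherwise $[s'-3\delta,s']$ and $[t,t+3\delta]$ are two opposite crossings of the site $B(c,10\rho)$, which we now use. Take $\mathsf x(t)$ uniform and independent of the medium. On the event considered, $\mathsf x(s')$ is a function of $\mathsf x(t)$ and $\Pi'$. Given these, $\mathsf x(s'-3\delta)$ and $\mathsf x(t+3\delta)$ have a joint density at most $R^C$, by Lemma 6.1(ii). The two flights leading away from the site thus form a typical pair in $\Pi'$, and Proposition 5.1 applies again. ∎

There are $O_*(R^{2.1})$ periods, each with $\lfloor R^{3.8}\rfloor$ grid times. Since $2.1+1.6<3.8$, the following holds w.o.p.

**(R)** *In every fast period, at least half of the grid times have no target whose last visit lies in a fast period.*

**Proposition 6.3.** *The following statements hold w.o.p., for $j\tau\le R^{5+\varepsilon}$.*

*(i) If $I_j$ is free, $I_{j+1}$ is fast, and the path up to time $(j+1)\tau$ has length at most $R^{6.1}$, then $I_{j+1}$ is free.*

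*(ii) For a given test function, $|\mathbb E(D_j1_{\{I_{j-2}\text{ is free}\}}\mid\mathcal F_{j-2})|\le2R^{-2.32}$.*

*Proof.* Decompose according to the first fresh target $(t,c)$ of the free period, and use the site $B(c,\rho)$. On that event the solution on $[0,t]$ is the same in $\Pi$ and $\Pi'$. So the event and the past on it are determined by $\mathsf x(0)$ and $\Pi'$. Condition on these. Then $\mathsf x(t+3\delta)$ has a density as in Lemma 6.1(i). By (3.2), w.o.p. the next $4\tau$ units of time are a flight in $\Pi'$. We apply Corollary 5.4 to $\Pi'$.

For (i), take as curve the path on $[0,t]$. W.o.p. some position in the middle third of $I_{j+1}$ is farther than $R^{0.015}$ from it. The nearest lattice point is a target. It was not visited before $t$, nor since $t$ by (3.2), so it is fresh.

For (ii), replace the density by its averages on cubes of side $R^{-N}$. The BV bound makes the $L^1$ error $O(R^{C-N})$. As $D_j$ is polynomially bounded, Corollary 5.4(i) gives the claim for large $N$. ∎

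## 7. Proof of Theorem 3.1

(i) Estimate (3.2) was proved in Section 4. For (3.3), let $v(0)$ be uniform in $R\le|v|\le2R$. Take $F=H/R^2$ for speeds in $[R/4,8R]$.

If $I_0,\dots,I_{j-2}$ are all fast, then $I_{j-2}$ is free by (R). This condition is $\mathcal F_{j-2}$-measurable. By Proposition 6.3(ii), (3.4) holds on it, and $D_j\preceq R^{-1.05}$ by (3.2). As long as all periods are fast, Lemma 4.1 gives
$$F(t)-F(0)\preceq R^{-\nu/2}+R^{-0.2}\qquad(0\le t\le32R^{5-\nu}),$$
where we also used $\mathcal AF\preceq R^{-5}$. For $\varepsilon$ small in terms of $\nu$, the speed therefore changes by a factor $1+o(1)$, and the periods do remain fast. Time reversal and a sum over dyadic scales finish the proof.

(ii) By part (i), w.o.p. the speed stays below $3R^{1+\varepsilon/4}$. So the whole path has length at most $R^{6.1}$. By (3.2), the speed in a period that is not fast is at most $2R^{1-10\varepsilon}$. We call such a period slow.

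Let $t_0=(j-2)\tau$. If $|v(t_0)|<R^{1-\varepsilon}/2$, then $D_j=0$ w.o.p. By Proposition 6.3(ii), it suffices to show that otherwise $I_{j-2}$ is free w.o.p.

By (3.3), the speed is then at least $R^{1-\varepsilon}/4$ on $[t_0-R^{5-6\varepsilon},t_0]$. If this interval contains $0$, all periods so far are fast and (R) applies. If it does not, it is enough by Proposition 6.3(i) to find one free period in it.

Suppose there is none. Each grid time $t$ has at least $c\rho^{d-1}|v(t)|\delta$ targets. By (R), there are at least
$$c\rho^{d-1}R^{6-7\varepsilon}$$
pairs, formed by a grid time and one of its targets, whose last visit lies in a slow period.

On the other hand, a slow period passes within $30\rho$ of at most $C\rho^{d-1}\tau R^{1-10\varepsilon}$ lattice points. Each of them is counted at most three times for that period, because the crossing of a target is itself a later visit. The number of pairs is thus at most
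$$C\rho^{d-1}R^{5+\varepsilon}R^{1-10\varepsilon}=C\rho^{d-1}R^{6-9\varepsilon}.$$
This is a contradiction. ∎

## Appendix. Proof of Lemma 6.1

We show that w.o.p. the derivative of the free end states with respect to the movable positions is onto, with smallest singular value at least $R^{-C}$, where $C$ does not depend on $A$.

Put the origin at $c$ and the $z$-axis along one crossing. On $|z|\le2\lambda$ all slopes are at most $2R^{-0.55}$.

*Step 1: duality.* Let $\eta$ solve the linearized equation $\ddot\eta=-\nabla^2W\eta$ along a crossing. A variation $\delta W$ of the potential produces a variation $\delta q$ with
$$\big[\eta\cdot\delta\dot q-\dot\eta\cdot\delta q\big]=-\int\eta\cdot\nabla\delta W\,dt.$$
One end is fixed, so every linear form on the variation of the other end arises from some $\eta$. Up to sign, its gradient with respect to the position $x$ of a scatterer is $\nabla_x\mathcal J$, where
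$$\mathcal J(x,U)=\int\eta\cdot\nabla U_x\,dt=\int|t'|\,(Z\cdot\nabla_X+\gamma)U_x(z,X(z))\,dz.$$
Here $U_x=U(\cdot-x,\cdot)$, the function $Z=(Z_y,Z_t)$ is the variation of the graph $X(z)$ that corresponds to $\eta$, and $\gamma=Z_t'/t'$. Both integrals are the first variation of $\int U_x\,dt$.

We measure $\eta$ by $|Z|+\lambda|Z'|+|\gamma|$ at $z=0$. This is equivalent to the norm of the linear form, up to powers of $R$. With two crossings $\mathcal J=\mathcal J_1+\mathcal J_2$, and we number and normalize them so that the first field has norm $1$ and the second has norm at most $1$. We must find a movable scatterer with $|\nabla_x\mathcal J|\ge R^{-C}$.

*Step 2: reduction to lines.* Let $\mathcal J^0$ be obtained from $\mathcal J$ by replacing $X$ and $Z$ by their tangents at $0$, and $t'$ and $\gamma$ by their values at $0$. We claim that
$$\nabla_x(\mathcal J-\mathcal J^0)\preceq R^{-3}\lambda^{3/2}.\tag{A.1}$$

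The first and second derivatives of $W$ have mean zero. By Lemma 4.1 and a net, w.o.p. their integrals at fixed time over all segments of length at most $2\lambda$ are $O_*(\lambda^{1/2})$. By (5.1),
$$y''=-t'(0)^2\nabla_yW(z,X(0))+O_*(R^{-2.5}),\qquad(\log|t'|)'\preceq R^{-2}.$$
Linearizing (5.1) gives $\gamma'\preceq R^{-2}$, $Z_t''\preceq R^{-3}$ and
$$Z_y''=-t'(0)^2\big(2\gamma(0)+(Z(0)+zZ'(0))\cdot\nabla_X\big)\nabla_yW(z,X(0))+O_*(R^{-2}/\lambda).$$
Integrating, we see that $X$ and $Z$ are within $O_*(R^{-2}\lambda^{3/2})$ of their tangents, while $\gamma$ and $\log|t'|$ vary by $O_*(R^{-2}\lambda)$. This proves (A.1).

*Step 3: a lower bound for lines.* Fix the data $X_j,X_j',Z_j,Z_j'$ at $z=0$. The crossings are opposite, so $t_1't_2'<0$. For a single crossing, set $\mathcal J_2^0=0$ and $X_2'=-X_1'$.

Let $T_s$ translate a scatterer in space-time by $s(1,X_2')$. This preserves $dx\,\pi(dU)$, and
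$$\mathcal J_j^0\circ T_s=|t_j'|\int\big((Z_j+(z+s)Z_j')\cdot\nabla_X+\gamma_j\big)U_x\big(z,\,X_j+zX_j'+s(X_j'-X_2')\big)\,dz.$$
For $j=2$ this is affine in $s$. A second difference in $s$ therefore removes the second crossing.

Drop the index $1$ from $Z,Z',\gamma$, and put
$$h=X_1'-X_2',\qquad w=\gamma h+2Z',\qquad\mathcal N=|h|^2|Z|+|h||w|.$$
Then $R^{-1}\preceq|h_t|\le|h|\le5R^{-0.55}$. The time component of $w$ is $\gamma(3t_1'-t_2')$. Because $t_1'$ and $t_2'$ have opposite signs, $|w|\ge|\gamma||h_t|$. It follows that
$$\mathcal N\succeq R^{-1}\big(|h|(|Z|+|\gamma|)+|Z'|\big)\succeq R^{-2}.\tag{A.2}$$

Consider scatterers whose centres have $z$-coordinate in $[0,1]$. Take the centred second difference of $\nabla_y\mathcal J^0\circ T_s$ with step $s_0=\lambda/10$, where $\nabla_y$ acts on the centre. Up to sign, it equals $|t_1'|s_0^2$ times
$$\big[(h\cdot\nabla_X)^2(Z\cdot\nabla_X)+(h\cdot\nabla_X)(w\cdot\nabla_X)\big]\nabla_yu+o(\mathcal N).\tag{A.3}$$
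Indeed, the tilt of the line contributes $O(R^{-0.55}\mathcal N)$. The term $zZ'$ contributes $O(|h|^2|Z'|)$. The Taylor remainder is $O\big(\lambda^2|h|^3(|h|(|Z|+|\gamma|)+|Z'|)\big)$. The last two are $o(\mathcal N)$ by (A.2).

The two terms in (A.3) are derivatives of $u$ of orders four and three. They are orthogonal for $\|\cdot\|$, by integration by parts and stationarity. By (2.1), (A.3) has norm at least $c\mathcal N$. It is also bounded by $C\mathcal N$, and its support has bounded measure. So it exceeds $c\mathcal N$ on a set of measure at least $c$.

Repeat the argument with the origin of $z$ moved to each integer in $[0,\lambda/10]$. Since $T_s$ preserves the intensity, the scatterers in the site with
$$|\nabla_x\mathcal J^0|\succeq R^{-3}\lambda^2\tag{A.4}$$
form a set of intensity at least $c\lambda$. The medium misses this set with probability at most $e^{-c\lambda}$. A polynomial net makes the conclusion simultaneous in the axis and all the data. As $\lambda\ge R^{0.01}$, (A.4) dominates (A.1), and the bound on the singular values follows.

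*Step 4: densities.* For large $A$, the properties of the medium used above survive displacements of size $R^{-A}$, up to constants. So w.o.p. they hold in all media compatible with $\mathcal G$.

There are at most $R^C$ movable coordinates. By the Cauchy–Binet formula we can select $2d$ of them in case (i), or $4d$ in case (ii), with a Jacobian determinant at least $R^{-C}$. The first and second derivatives of the end states are also at most $R^C$. For large $A$, the selected Jacobian matrix thus varies over the product of the cubes by much less than its smallest singular value.

With the other coordinates fixed, the map is therefore a diffeomorphism of a cube onto its image, with polynomial $C^2$ bounds on it and on its inverse. The image of the uniform law has a density with polynomially bounded supremum and BV norm. Averaging over the other coordinates preserves both bounds. ∎
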